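\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bfz}{{\mathbb Z}}
\newcommand{\bfr}{{\mathbb R}}
\newcommand{\bfc}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cpk}{{\mathbb{CP}}^2}
\newcommand{\cpkk}{{\overline{{\mathbb{CP}}^2}}}

\begin{document}

\title{Small exotic 4--manifolds with positive signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $5\cpk\#4\cpkk$ carries infinitely many smooth structures,
infinitely many of which are symplectic. As a consequence, every lattice point
with $8\chi_h<c_1^2\leq\frac{25}{3}\chi_h$ is realized by infinitely many
simply connected symplectic 4--manifolds.
\end{abstract}

\maketitle

\section{Introduction}

For a fixed odd value of $b_2^+$, exotic simply connected 4--manifolds become
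harder to construct as $b_2^-$ decreases. Stipsicz and Szab\'o \cite{SS} found
infinitely many smooth structures on $3\cpk\#9\cpkk$. Symplectic sums and
Luttinger surgeries later brought the number of negative summands down to four,
and gave examples of signature $-1$ for every odd $b_2^+$ \cite{ABBKP, AP}.
Signature zero took much longer. After the work of Baykur and Hamada \cite{BH},
it was reached for all odd $b_2^+\geq3$ by Baykur \cite{Bay}.

In positive signature the known symplectic examples, apart from $\cpk$, are
much larger \cite{St, AS}. The smallest simply connected ones in the literature
known to us are those of Akhmedov, Sakall{\i} and Yeung \cite{ASY}, which have
$b_2^+\geq17$. Reversing the orientation of an example with negative signature
does not help when $b_2^-$ is even. (Exotic definite manifolds have recently
been derived from the exotic 4--spheres announced by OpenAI \cite{AP2}, but
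these are not symplectic.) We prove that small examples exist in positive
signature as well.

\begin{thm}\label{t:m1}
There are infinitely many pairwise nondiffeomorphic symplectic 4--manifolds
homeomorphic to $5\cpk\#4\cpkk$. The same topological 4--manifold also has
infinitely many smooth structures which support no symplectic form.
\end{thm}

These manifolds have $\chi_h=3$ and $c_1^2=25=9\chi_h-2$. Summing them along
tori, we fill a wedge of the geography plane above the line of signature zero,
with no exceptional points.

\begin{thm}\label{t:m2}
The conclusions of Theorem~\ref{t:m1} hold for $m\cpk\#n\cpkk$ whenever $m$ is
odd and $\frac{5m-1}{6}\leq n<m$. In particular, every pair of integers with
$8\chi_h<c_1^2\leq\frac{25}{3}\chi_h$ is realized by a simply connected
symplectic 4--manifold.
\end{thm}

Symplectic forms are always required to induce the given orientation. Among the
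indefinite manifolds $(2k+1)\cpk\#2k\cpkk$ of signature one, the theorem covers
all but $3\cpk\#2\cpkk$, which we were unable to reach. We also do not decide
whether our examples are minimal. Blowing down if necessary, we obtain in any
case a minimal, and hence irreducible \cite{HK}, simply connected symplectic
4--manifold with $b_2^+=5$ and $b_2^-\leq4$.

As in \cite{SS}, we take an elliptic fibration with large singular fibers,
modify it near some regular fibers, and remove a configuration of spheres which
contains long chains of fiber components. Our configuration is indefinite, and
what replaces it is not a rational ball. The replacement is assembled from two
complex hyperbolic surfaces with cusps, which come from a line arrangement of
Hirzebruch \cite{Hi} and were studied by Di Cerbo and Stover \cite{DS}. Their
cusps are compactified by tori of negative square, so they cannot be glued by an
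ordinary symplectic sum. In a variant of Symington's 3--fold sum \cite{Sy1} the
chains make up exactly the missing self--intersection. One fishtail fiber is
left over, and we use it to kill the fundamental group.

\section{Elliptic fibrations and symplectic tubes}

We write $T^2=\bfr^2/\bfz^2$ and let $\omega_F$ be its standard area form. In
the mapping class group $SL(2;\bfz)$ the right--handed Dehn twist along a
primitive vector $v=(i,j)$ is
$t_v=\left(\begin{smallmatrix}1-ij&i^2\\-j^2&1+ij\end{smallmatrix}\right)$. For
\[
v_6=(1,0),\qquad v_3=(0,1),\qquad v_2=(1,1),\qquad v_1=(4,1)
\]
we have
\begin{equation}\label{e:word}
t_{v_6}^6\,t_{v_3}^3\,t_{v_2}^2\,t_{v_1}=
\begin{pmatrix}1&6\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-3&1\end{pmatrix}
\begin{pmatrix}-1&2\\-2&3\end{pmatrix}
\begin{pmatrix}-3&16\\-1&5\end{pmatrix}=1 .
\end{equation}
This word describes a fibration on the rational elliptic surface $E(1)$ with
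singular fibers $I_6,I_3,I_2,I_1$, see \cite{Be, Mo}. We will need an explicit
symplectic form on it.

We use the toric description of a neighborhood of an $I_n$ fiber. In the
$(q,p)$--plane take the convex hull of the points
$(\frac in,\frac{i(i-1)}{2n})$, $i\in\bfz$. Its edges have directions $(1,i)$.
It is therefore the moment polygon of a toric 4--manifold containing an infinite
chain of $(-2)$--spheres, with symplectic form
$\omega=dq\wedge d\alpha+dp\wedge d\beta$, where $\alpha,\beta\in\bfr/\bfz$.
The symplectomorphism
\[
(q,p,\alpha,\beta)\mapsto
\bigl(q+1,\ p+nq+\tfrac{n-1}{2},\ \alpha-n\beta,\ \beta\bigr)
\]
generates a free action which preserves $r=p-\frac12(nq^2-q)$. Let $N_n$ be the
part of the quotient where $r\leq1$. This is a neighborhood of an $I_n$ fiber,
and its vanishing cycle is the $\alpha$--circle. With $q'=q-\frac1{2n}$ and
$\alpha'=\alpha+nq'\beta$ we get
\[
\omega=dq'\wedge d\alpha'+dr\wedge d\beta .
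\]
So near its boundary $N_n$ is a flat $T^2$--bundle over an annulus. Its
monodromy is linear, and $\omega$ is the sum of $\omega_F$ and an area form of
the base.

Take the flat $T^2$--bundle over the four--holed sphere given by \eqref{e:word},
with a symplectic form of the same kind, and cap it off with $N_6,N_3,N_2,N_1$.
From now on $E(1)$ denotes this symplectic manifold. Let $U_n\subset S^2$ be the
disk under $N_n$. We fix a disk $U$ in the four--holed sphere which meets
$U_6,U_3,U_2,U_1$ in arcs of its boundary, in this cyclic order. We choose it so
that the fibration over $U$ is $T^2\times U$, with vanishing cycles
$v_6,v_3,v_2,v_1$.

Let $\gamma(\tau)$ be an oriented arc in the base of the flat bundle and let $v$
be a primitive vector. A \emph{tube of slope $v$} over $\gamma$ is a cylinder
which meets the fiber over $\gamma(\tau)$ in the circle $c(\tau)+\bfr v$, where
\[
\omega_F(c'(\tau),v)>0 .
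\]
A tube is symplectic, and $(\partial_\tau,v)$ is its symplectic orientation. It
is determined by the increasing function $\omega_F(c(\tau),v)$, which only
matters modulo $\bfz$. Hence any two germs of tubes of slope $v$, given at the
two ends of $\gamma$, extend to a tube over $\gamma$.

\begin{lem}\label{l:disks}
Let $n\geq2$, and let $C_n\subset N_n$ be the chain of $n-1$ components of the
singular fiber on which $0\leq q\leq1-\frac1n$. There are two disjoint
symplectic disks in $N_n$, invariant under the $\alpha$--circle, which meet
$C_n$ only at their centers. The centers are the two ends $q=0$ and
$q=1-\frac1n$ of the chain, and the intersections are orthogonal. Near
$\partial N_n$ the disks are tubes of slopes $v_n$ and $-v_n$ over any two
prescribed distinct outward radial arcs.
\end{lem}

\begin{proof}
The $\alpha$--circle acts freely away from the nodes, with circle valued moment
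map $q$. Its orbit space is a solid torus whose core is the image of the
singular fiber. An arc in the orbit space on which $dq\neq0$ has symplectic
preimage. Start two such arcs at the ends of the image of $C_n$, following the
remaining part of the core, so that $q$ increases on one and decreases on the
other. Let them leave the core before they meet, and run to the boundary at the
two prescribed values of $\beta$. Their preimages are the required disks.
\end{proof}

\section{The construction for $b_2^+=5$}

\subsection{A configuration of spheres}

We will join the disks of Lemma~\ref{l:disks} three at a time. The piece used
for this is of the kind that occurs in link surgery \cite{FS}, but it will be
attached along different tori.

\begin{lem}\label{l:W}
There is a compact symplectic 4--manifold $W=S^1\times Q$, with boundary
$(T_G\times S^1)\sqcup(T_H\times S^1)$ for 2--tori $T_G$ and $T_H$, which
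contains a properly embedded symplectic pair of pants $P$ with the following
properties.
\begin{enumerate}
\item The symplectic form has constant coefficients in a collar of $\partial W$.
Its restriction to $\partial W$ is pulled back from forms of area $1$ on $T_G$
and $T_H$.
\item In the collar $P$ consists of flat cylinders. Two of its boundary circles
lie in parallel copies of $T_G$ and form a basis of $H_1(T_G)$. The third is a
primitive curve in $T_H$.
\item $P$ has a nowhere zero normal vector field which is constant in the collar.
\item The loops in $T_G$ and $T_H$ normally generate $\pi_1(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Pi$ be a pair of pants with oriented boundary circles $a_0,a_1,a_2$. Let
$\iota$ be the orientation preserving involution which exchanges $a_1$ and $a_2$
and rotates $a_0$, and let $Q=\Pi\times\bfr/\bigl((z,y+1)\sim(\iota z,y)\bigr)$
be its mapping torus. Choose an $\iota$--invariant area form $\omega_\Pi$ and an
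$\iota$--invariant closed 1--form $\eta$ with periods $-2,1,1$ on $a_0,a_1,a_2$,
both with constant coefficients near $\partial\Pi$. Choose also a map
$f\colon\Pi\to S^1=\bfr/\bfz$ of degrees $-1,0,1$ on these circles, linear in
the angle near $\partial\Pi$. With $x$ the coordinate of $S^1$, put
\[
\omega=L\,\omega_\Pi+dx\wedge(2\,dy+\eta),\qquad
P=\{(f(z),z,0)\mid z\in\Pi\}.
\]
The form $\omega$ is symplectic for every $L>0$, and $P$ is symplectic for large
$L$. The field $\partial_x$ gives (3).

We also write $x$ for the class of the $S^1$ factor. Let $y_0$ be the straight
loop in $\partial Q$ along which $y$ increases by $1$ while $z$ travels halfway
around $a_0$. The form $2\,dy+\eta$ has integral periods on $\partial Q$, and its
periods on $a_1$ and on $y_0$ are $1$. Thus $\omega$ is integral on both boundary
3--tori, and it evaluates to $\pm1$ on the subtori
\[
T_G=\langle a_1,\ a_1+x\rangle\qquad\mbox{and}\qquad
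T_H=\langle a_0-x,\ y_0\rangle .
\]
It follows that each boundary component is the product of this subtorus and a
circle tangent to the kernel of $\omega|_{\partial W}$, which proves (1). The
boundary circles of $P$ represent $a_1$, $a_1+x$ and $a_0-x$, which proves (2).
Finally $x$, $a_1$ and $y_0$ normally generate $\pi_1(W)$.
\end{proof}

\begin{prop}\label{p:Z}
There is a closed symplectic 4--manifold $Z$ with $e(Z)=12$ and $\sigma(Z)=-8$
which contains a configuration
\[
D=S_1\cup S_2\cup C_2\cup C_3\cup C_6
\]
of orthogonally intersecting symplectic spheres. Here $S_1$ and $S_2$ have square
$-3$ and meet in one point $C_1$. For $n=2,3,6$, the $C_n$ are disjoint chains of
$n-1$ spheres of square $-2$, each joining $S_1$ to $S_2$. Moreover, there is a
symplectic torus $F\subset Z-D$ of square zero such that
\begin{enumerate}
\item the meridians of $S_1$ and $S_2$ are trivial in $\pi_1(Z-D-F)$;
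\item the map $\pi_1(D)\to\pi_1(Z-F)$ is onto;
\item the loop which runs from $C_2$ to $C_3$ in $S_1$ and returns in $S_2$ is
trivial in $\pi_1(Z-F)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first choose four small disks $G_1,G_2,H_1,H_2$ and six arcs in $U$. Draw two
parallel chords from $U_3$ to $U_2$, the second being the one nearer to $U_6$ and
$U_1$. Put $G_i$ in the middle of the $i$th chord, cutting it into two arcs. Put
$H_1$ in the strip between the chords. Join it to $U_6$ by an arc which crosses
the second chord once, between $G_2$ and $U_2$. Let $R$ be the complementary
region of these arcs which is adjacent to $U_1$. Put $H_2$ in $R$, and join it to
$U_6$ inside $R$. All six arcs are oriented away from the disks $U_n$.

Assign the slopes $\epsilon v_6,v_3,v_2$ to the arcs from $U_6,U_3,U_2$ which end
on $H_1$ or $G_1$. Assign the opposite slopes to the arcs which end on $H_2$ or
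$G_2$. Since $v_6$ and $v_2$ form a basis of $\bfz^2$, tubes over the two crossing
arcs meet transversally in a single point. Its sign depends only on the arcs and
the slopes, and we choose $\epsilon=\pm1$ to make it positive.

Remove the preimages of the four disks from $E(1)$ and glue in two copies
$W_1,W_2$ of $W$. The boundary components $T_G\times S^1$ and $T_H\times S^1$ of
$W_i$ are identified with $T^2\times\partial G_i$ and $T^2\times\partial H_i$. On
$T_G$ and $T_H$ we use area preserving linear maps which carry the oriented
boundary circles of $P$ to the negatives of the assigned slopes. Such maps exist
because $v_2,v_3$ is a basis, and the two circles in $T_G$ may be matched with the
two arcs in either order. On the $S^1$ factors we choose the sign which makes the
gluing orientation reversing. The two symplectic forms have constant coefficients
and agree on the 3--tori, so the identification extends to an affine
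symplectomorphism of collars. We obtain a symplectic manifold $Z$. As
$e(W)=\sigma(W)=0$, it has the Euler characteristic and the signature of $E(1)$.

The three ends of $P\subset W_i$ continue into the flat bundle as germs of tubes
with the assigned slopes. Connect them by tubes to the disks of
Lemma~\ref{l:disks}. The result is an embedded symplectic sphere $S_i$, and $S_1$
and $S_2$ meet each chain at opposite ends. The normal field of $P$ extends over
each of the three tubes and punctured disks as a nowhere zero field invariant
under the circle action. At the center of a disk the action has weights $(1,-1)$,
so the field has index $-1$ there. Hence $[S_i]^2=-3$. A local isotopy makes the
positive intersection of $S_1$ and $S_2$ orthogonal \cite[Lemma~2.3]{Go}. Let $F$
be a fiber over a generic point of $R$ outside $H_2$.

The 3--torus $T^2\times\partial H_i$ meets $D$ in a single circle of slope
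$\pm v_6$, which lies in $S_i$. Since $v_1,v_6$ is a basis, a torus
$v_1\times\partial H_i$ meets $D$ transversally in one point. So the meridian of
$S_i$ is a commutator of $v_1$ with another loop. The curve $v_1$ over
$\partial H_2$ bounds a vanishing disk of the fishtail fiber lying over a path in
$R$, and this disk misses $D\cup F$. Thus the meridian of $S_2$ is trivial. From
$\partial H_1$ we can reach $R$ by crossing only the second chord. The
corresponding vanishing disk meets $D\cup F$ only in $S_2$, so the meridian of
$S_1$ is trivial too. This proves (1).

The manifold $Z-F$ is the union of $W_1$, $W_2$ and the part $E'$ of $E(1)$ over a
sphere with five holes. The vanishing cycles kill the loops in the fiber of $E'$,
so $\pi_1(W_i)$ maps trivially to $\pi_1(Z-F)$ by Lemma~\ref{l:W}(4). The group
$\pi_1(E')$ is that of the base. It is normally generated by loops around the
$G_i$ and $H_i$, which lie in the $W_i$, so it maps trivially as well. Therefore
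$\pi_1(Z-F)$ is the fundamental group of the graph with vertices $E',W_1,W_2$ and
one edge for each of the four 3--tori.

The loop in (3) enters and leaves each $W_i$ through the same 3--torus, so it is
trivial. Next, start at $C_1$, follow $S_1$ through $W_1$ to $C_2$, and return
along the tube of $S_2$. This loop passes once through $W_1$, from one boundary
component to the other, and avoids $W_2$. Similarly we can follow $S_2$ from $C_1$
through $W_2$ to $C_6$, and return along the tube of $S_1$. These two loops
generate $\pi_1(Z-F)$, which proves (2).
\end{proof}

\subsection{Two bielliptic surfaces}

Let $\zeta=e^{2\pi i/3}$, $\theta=1-\zeta$ and
$\cO=\bfz[\zeta]=\bfz\oplus\bfz\theta$. In $\bfc^2$, with coordinates $(w,u)$,
consider the lines
\[
w=c\quad(c\in\cO)\qquad\mbox{and}\qquad
w=\zeta^ju+c\quad(c\in\theta\cO,\ j=0,1,2).
\]
Two of them can meet only at a point of
$\Lambda=\{(a,b)\in\cO^2\mid a\equiv b \bmod\theta\}$, and exactly four pass
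through each point of $\Lambda$. For $k=1,2$ let $\Gamma_k$ be the group generated
by
\[
s_k(w,u)=(\zeta w,\ u+k\theta)\qquad\mbox{and}\qquad t_k(w,u)=(w+1,\ u+1).
\]
The commutator $[t_k,s_k]=t_ks_kt_k^{-1}s_k^{-1}$ is the translation by
$(\theta,0)$. It follows that $\Gamma_k$ consists of the maps
\[
(w,u)\mapsto(\zeta^jw+a,\ u+b),\qquad
(a,b)\in\Lambda,\quad b=i+jk\theta,\quad i,j\in\bfz .
\]
This group acts freely and cocompactly, and it has $k$ orbits on $\Lambda$. It has
two orbits on the set of lines, represented by $w=0$ and $w=u$. The stabilizers of
these two lines are free abelian, with bases $(g_k,s_k)$ and $(t_k,h_k)$
respectively, where
\begin{equation}\label{e:gh}
g_k=t_k\cdot s_kt_ks_k^{-1}\cdot s_k^2t_ks_k^{-2},\qquad
h_k=s_k^3\,[t_k,s_k]^{3k}
\end{equation}
are the translations by $(0,3)$ and $(3k\theta,3k\theta)$. The orientations that
these bases define on the two lines do not depend on $k$.

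Let $V_k$ be the blow--up of $\bfc^2/\Gamma_k$ at the $k$ points of
$\Lambda/\Gamma_k$. Then $e(V_k)=k$, $c_1^2(V_k)=-k$ and $\pi_1(V_k)=\Gamma_k$. The
lines $w=0$ and $w=u$ give disjoint smooth elliptic curves $A_k$ and $B_k$ in
$V_k$. Before the blow--up their normal bundles are flat, and they have one and
three branches, respectively, through each of the $k$ points. Hence
\[
[A_k]^2=-k,\qquad[B_k]^2=-3k .
\]
(The complement of $A_k\cup B_k$ is the complex hyperbolic surface mentioned in the
introduction. We will not need this fact.) Let $E_k$ be the exceptional sphere over
the origin, and put $D_k=A_k\cup B_k\cup E_k$. We label the four double points of
$D_k$ by $n=1,2,3,6$. The point $A_k\cap E_k$ gets the label $3$. The point of
$B_k\cap E_k$ on the branch $w=u$ gets the label $2$, and the other two get $1$
and $6$.

\begin{lem}\label{l:area}
For any $\rho_1,\rho_2>0$ there are symplectic forms on $V_1$ and $V_2$, compatible
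with the complex structures, for which the curves of $D_k$ meet orthogonally, $E_k$
has area $\rho_k$, the areas of $A_1$ and $A_2$ agree, and the areas of $B_1$ and
$B_2$ agree.
\end{lem}

\begin{proof}
Give the $w$--plane and the $u$--plane flat forms for which $\bfc/\cO$ has area
$\xi_k$ and $\xi_k'$ respectively. If these numbers are large, we can perform the
standard $U(2)$--invariant K\"ahler blow--up of size $\rho_k$ at each of the $k$
points. The intersections are then orthogonal, and $A_k$ and $B_k$ have areas
$k(3\xi_k'-\rho_k)$ and $3k(\xi_k+\xi_k'-\rho_k)$. Choose $\xi_2,\xi_2'$ large and
solve for $\xi_1,\xi_1'$, which are then large too.
\end{proof}

\subsection{The gluing}

We now glue $V_1$, $V_2$ and $Z$ together along the four pairs of curves
\begin{equation}\label{e:pairs}
(A_1,A_2),\qquad(B_1,B_2),\qquad(E_1,S_1),\qquad(E_2,S_2).
\end{equation}
For the label $n=1$ the local picture is that of the 3--fold sum \cite{Sy1}. For
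the other labels it is different, so we give the details.

A configuration of orthogonally intersecting symplectic surfaces has a
neighborhood symplectomorphic to the standard plumbing with the same genera,
squares and areas \cite{Sy2, GS}. In the plumbing each surface is fixed by a
Hamiltonian circle action rotating its normal disks. These actions are part of a
toric structure near each double point, and along each of the chains $C_n$. We can
therefore undo the symplectic cut along each surface. This replaces the smooth
points of the configuration by circles and the double points by tori, and the
result is a compact symplectic manifold with corners. Each of its faces is a circle
bundle over a surface with boundary, and the symplectic form restricts there to the
pull--back of an area form. Let $V_k^\circ$ be obtained in this way from
$(V_k,D_k)$.

For $n=1,2,3,6$ the vectors
\[
f_0=(0,-1),\qquad f_1=(1,0),\qquad f_2=(-1,n)
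\]
divide $\bfr^2$ into three cones. Give $T^2\times\bfr^2$ its standard symplectic
form. Since $f_0,f_k$ is a basis of $\bfz^2$, we can identify $V_k^\circ$ near its
corner labeled $n$ with the part of $T^2\times\bfr^2$ over a neighborhood of the
origin in the cone $\langle f_0,f_k\rangle$. We do this so that the face over $E_k$
lies along $f_k$.

For $n>1$ the moment image of a neighborhood of $C_n\subset Z$ lies in the cone
$\langle f_1,f_2\rangle$, with $S_k$ along $f_k$. The tip of the cone is cut off by
edges of directions $(-1,1),\ldots,(-1,n-1)$, which correspond to the spheres of
the chain. After undoing the cuts along $D$, we add the product of $T^2$ and the
missing tip. For $n=1$ nothing is missing. We call the result $Z^\circ$. It is a
copy of the complement of an open regular neighborhood of $D$, and it has two faces
and four corners. In Lemma~\ref{l:area} we take $\rho_k$ to be the area of the base
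of the face of $Z^\circ$ over $S_k$.

\begin{prop}\label{p:glue}
The faces of $V_1^\circ$, $V_2^\circ$ and $Z^\circ$ can be glued in the pairs
\eqref{e:pairs}, matching corners with equal labels, to give a closed symplectic
4--manifold. The induced orientation preserving maps $A_1\to A_2$ and $B_1\to B_2$
can be chosen in any isotopy classes.
\end{prop}

\begin{proof}
Near the corners labeled $n$ the three pieces already fit together, as subsets of
$T^2\times\bfr^2$. This identifies each pair of faces near their boundaries,
reversing the circle actions. Let $(\Sigma,\Sigma')$ be one of the pairs
\eqref{e:pairs}. The bases of the two faces are diffeomorphic and have the same
area. By Moser's argument their identification near the boundary extends to an area
preserving diffeomorphism, in any prescribed isotopy class of orientation
preserving maps $\Sigma\to\Sigma'$.

A lift of this map to the circle bundles which reverses the actions is the same as
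a unit section of the tensor product of the two normal bundles, away from the
double points. Such a section is given near each double point. It extends if and
only if its winding numbers add up to $[\Sigma]^2+[\Sigma']^2$.

To find a winding number, let $f$ be the direction of the ray under the face. Let
$d$ and $d'$ be the primitive directions of the other edges which leave the
corresponding vertices of the two moment polygons. Then $d+d'=cf$ for an integer
$c$. Take toric complex coordinates $(z_1,z_2)$ and $(z_1',z_2')$ with
$\Sigma=\{z_2=0\}$ and $\Sigma'=\{z_2'=0\}$. Their weights are $(f,d)$ and
$(f,d')$, so the identification reads
\[
\arg z_1'=\arg z_1,\qquad \arg z_2+\arg z_2'=c\,\arg z_1 .
\]
The winding number is therefore $c$.

Along $f_0$ we have $d+d'=f_1+f_2=-nf_0$, so $c=-n$. Along $f_1$ we have
$d+d'=f_0+(-1,1)=-f_1$, and along $f_2$ we have $d+d'=f_0+(1,1-n)=-f_2$, so $c=-1$
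in both cases. The conditions for extending the sections are thus
\[
[A_1]^2+[A_2]^2=-3,\qquad[B_1]^2+[B_2]^2=-(1+2+6),\qquad[E_k]^2+[S_k]^2=-4,
\]
and all of them hold.

We have now identified the faces by maps which preserve the restriction $\omega_0$
of the symplectic form. On each face choose a connection form $\lambda$ which has
constant coefficients in the toric charts. By the coisotropic neighborhood theorem
the two sides have collars, with coordinate $\tau\geq0$ and $\tau\leq0$, in which
the symplectic form is $\omega_0+d(\tau\lambda)$. In the toric charts linear
collars have this property, and the relative version of the theorem allows us to
use them there. These collars and the four charts in $T^2\times\bfr^2$ define the
smooth structure and the symplectic form on the union.
\end{proof}

Let $X$ be the manifold given by Proposition~\ref{p:glue} when the maps
$A_1\to A_2$ and $B_1\to B_2$ act on fundamental groups by
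\begin{equation}\label{e:maps}
g_1\mapsto g_2s_2,\quad s_1\mapsto s_2\qquad\mbox{and}\qquad
t_1\mapsto t_2,\quad h_1\mapsto t_2h_2 .
\end{equation}
Both maps have determinant $1$ in the given bases, so they preserve orientation.
The torus $F\subset Z^\circ$ is a symplectic torus of square zero in $X$.

\subsection{The homeomorphism type}

\begin{prop}\label{p:pi}
The manifolds $X-F$ and $X$ are simply connected.
\end{prop}

\begin{proof}
It suffices to show that $\pi=\pi_1(X-F)$ is trivial. We begin with the meridians
of the removed curves. The fundamental group of the corner torus labeled $1$ is
generated by the meridians of $S_1$ and $S_2$, so it maps trivially to $\pi$ by
Proposition~\ref{p:Z}(1). This torus also carries the meridians of $E_k$ and $B_k$.
On the face over the sphere $E_k$, the meridian of $A_k$ is a product of conjugates
of the meridians of $B_k$ and $E_k$ and their inverses, so it is trivial too. Each
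corner torus is generated by two meridians of curves in $D_1$, so all four map
trivially to $\pi$. This takes care of the meridians of the spheres in the chains.
It follows that the maps from $\pi_1(V_k^\circ)$ and $\pi_1(Z^\circ-F)$ to $\pi$
factor through $\Gamma_k$ and $\pi_1(Z-F)$.

Put the base point on the corner labeled $2$, and let
$N=V_1^\circ\cup V_2^\circ$. This meets $Z^\circ$ in the connected 3--manifold
$\partial Z^\circ$, whose fundamental group surjects onto $\pi_1(D)$. By
Proposition~\ref{p:Z}(2) and Van Kampen's theorem, $\pi_1(N)\to\pi$ is onto.

Let $\gamma_k$ be a path in the face over $E_k$ from the base point to a fixed
point of the corner labeled $3$. The intersection $V_1^\circ\cap V_2^\circ$ has two
components, so $\pi_1(N)$ is generated by $\pi_1(V_1^\circ)$, $\pi_1(V_2^\circ)$
and the loop $\gamma_1\gamma_2^{-1}$. This loop lies in $Z^\circ$, and it is
trivial in $\pi$ by Proposition~\ref{p:Z}(3). Hence $\pi$ is generated by the
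images of $s_1,t_1,s_2,t_2$.

We identify $\pi_1(V_k)$ with $\Gamma_k$ by lifting the base point to the
exceptional sphere over the origin. Based loops in the face over $B_k$ then map
onto the stabilizer of $w=u$. Loops in the face over $A_k$, based by $\gamma_k$,
map onto the stabilizer of $w=0$. As $\gamma_1$ and $\gamma_2$ are homotopic in
$X-F$, the identifications \eqref{e:maps} hold in $\pi$ without any conjugation:
\[
s_1=s_2,\qquad t_1=t_2,\qquad g_1=g_2s_2,\qquad h_1=t_2h_2 .
\]
By \eqref{e:gh} the first two relations give $g_1=g_2$. The third then gives
$s_1=s_2=1$. Now \eqref{e:gh} shows that $h_1=h_2=1$, and the fourth relation gives
$t_1=t_2=1$.
\end{proof}

\begin{prop}\label{p:hom}
The 4--manifold $X$ is homeomorphic to $5\cpk\#4\cpkk$.
\end{prop}

\begin{proof}
The configuration $D$ consists of ten spheres with twelve double points, so
$e(D)=8$. Similarly $e(D_k)=-2$. Faces and corners have Euler characteristic zero,
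hence
\[
e(X)=(1+2)+(2+2)+(12-8)=11 .
\]

To compute $c_1^2(X)$, collapse the circle orbits in the faces and the four corner
tori. The quotient $X_0$ is the union of $V_1$, $V_2$ and the space obtained from
$Z$ by contracting the chains. The class $[X]$ maps to the sum of their fundamental
classes. Choose a compatible almost complex structure on $X$ which is invariant
under the circle actions along the faces and under the torus actions in the toric
charts. These actions are free, so the canonical bundle of $X$ descends to a line
bundle on $X_0$.

Near a curve $\{z_2=0\}$ an invariant frame of the canonical bundle is
$dz_1\wedge dz_2/z_2$. Near a double point, and along a chain, it is the toric form
$dz_1\wedge dz_2/z_1z_2$. These frames have simple poles along the curves. So the
line bundle on $X_0$ pulls back to $K_{V_k}+D_k$ on $V_k$ and to $K_Z+D$ on $Z$,
and
\[
c_1^2(X)=(K_{V_1}+D_1)^2+(K_{V_2}+D_2)^2+(K_Z+D)^2 .
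\]
By adjunction $K_{V_k}\cdot D_k=4k-1$. Also $K_{V_k}^2=-k$ and $D_k^2=7-4k$, so
$(K_{V_k}+D_k)^2=3k+5$. On $Z$ we have $K_Z^2=2e(Z)+3\sigma(Z)=0$, $K_Z\cdot D=2$
and $D^2=-6-16+24=2$, so $(K_Z+D)^2=6$. Thus $c_1^2(X)=8+11+6=25$ and
\[
\sigma(X)=\tfrac13\bigl(c_1^2(X)-2e(X)\bigr)=1 .
\]
The intersection form of the simply connected manifold $X$ has rank $9$ and
signature $1$. It is therefore odd and diagonal, and Freedman's theorem \cite{Fr}
applies.
\end{proof}

We produce the infinite families by the knot surgery argument of Fintushel and
Stern.

\begin{lem}\label{l:knot}
Let $M$ be a closed symplectic 4--manifold with $b_2^+(M)>1$ and $\sigma(M)\neq0$.
Suppose that $F\subset M$ is a symplectic torus of square zero, and that $M-F$ is
simply connected and contains a closed surface of odd square. Then there are
infinitely many pairwise nondiffeomorphic symplectic 4--manifolds homeomorphic to
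$M$, and infinitely many which admit no symplectic form.
\end{lem}

\begin{proof}
Let $M_K$ be the result of knot surgery along $F$ with a knot $K$. It is simply
connected and odd, with the same $e$ and $\sigma$ as $M$, so it is homeomorphic to
$M$. By \cite{FS, FS6} it is symplectic if $K$ is fibered, and its Seiberg--Witten
invariant is
\[
SW_{M_K}=SW_M\cdot\Delta_K(\exp(2[F])).
\]
Since $\sigma(M)\neq0$, any diffeomorphism between two of these manifolds preserves
orientation. By Taubes \cite{T1, T2}, the canonical class of a symplectic
4--manifold with $b_2^+>1$ is a vertex of the convex hull of the basic classes, and
its invariant is $\pm1$.

Let $K$ be the twist knot with $\Delta_K=jt-(2j-1)+jt^{-1}$. The greatest common
divisor of the values of $SW_{M_K}$ at the vertices of the convex hull is then $j$.
For $j\geq2$ these manifolds are thus pairwise nondiffeomorphic and not symplectic.
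If $K$ is fibered of genus $j\geq1$, then two basic classes of $M_K$ differ by
$l[F]$ for some $l\geq4j$. So the largest divisibility of a nonzero difference of
basic classes is unbounded in $j$, and fibered knots give infinitely many
diffeomorphism types.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:m1}]
The class $[F]$ is primitive by Proposition~\ref{p:pi}. The lattice
$[F]^\perp/[F]$ is therefore unimodular of signature $1$, and so it is odd. Hence
$X-F$ contains a closed surface of odd square. The theorem now follows from
Proposition~\ref{p:hom} and Lemma~\ref{l:knot}.
\end{proof}

\subsection{4--manifolds with larger $b_2^+$}

To increase $\chi_h$ without changing the signature we use a variant of the
surgeries of Fintushel, Park and Stern \cite{FPS}.

\begin{lem}\label{l:Y}
For each $l\geq1$ there is a closed symplectic 4--manifold $Y_l$ with $e(Y_l)=4l$
and $\sigma(Y_l)=0$, containing a framed symplectic torus $T$ whose push--off
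normally generates $\pi_1(Y_l-T)$.
\end{lem}

\begin{proof}
Let $a_i,b_i$ and $c_j,d_j$ be the standard curves on the factors of
$\Sigma_2\times\Sigma_{l+1}$. Put $T=a_2\times d_1$. Perform Luttinger surgeries
\cite{ADK} with coefficient $1$ on the following tori, along the underlined curves:
\[
\underline{a_1}\times c_1,\quad \underline{b_1}\times c_1',\quad
a_2'\times\underline{c_1},\quad \underline{b_2}\times c_2,\quad
a_1\times\underline{c_j},\quad a_1'\times\underline{d_j}\quad(2\leq j\leq l+1).
\]
Primes denote parallel copies. These tori and $T$ are disjoint, and each of them
has a dual product torus which misses the others. In particular $T$ remains
homologically essential, so a perturbation of the form makes it symplectic
\cite{Go}. We give it the product framing.

In the complement of all the tori, each meridian is a commutator of the two curves
of the dual torus. Also, any two product copies of one standard curve are freely
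homotopic there. Indeed, the curves which must be avoided in the other factor do
not separate it.

Now kill $a_2$ and $d_1$. The duals of the first four tori are $b_1\times d_1$,
$a_1\times d_1$, $b_2\times d_1$ and $a_2\times d_2$. So their meridians die, and
the surgery relations kill $a_1,b_1,c_1,b_2$. The duals of the remaining tori,
including $T$, have $b_1$ or $b_2$ as a factor. Hence all meridians die, and so do
all $c_j$ and $d_j$. These loops normally generate the group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:m2}]
Put $s=m-n$ and $l=\frac{m+1}{2}-3s$. The hypotheses say that $s\geq1$ and
$l\geq0$. Form the symplectic sum \cite{Go} of $T^2\times S^2$, along distinct torus
fibers, with $s$ copies of $(X,F)$ and, if $l>0$, with $(Y_l,T)$. The result $M$ has
signature $s$ and $\chi_h=3s+l=\frac{m+1}{2}$.

Let $F'$ be a further torus fiber. In $M-F'$ the loops in the fiber are trivial,
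because $X-F$ is simply connected. Then $\pi_1(Y_l-T)$ maps trivially by
Lemma~\ref{l:Y}. So the meridians of all the fibers used in the sum are trivial,
and $M-F'$ is simply connected. It contains a surface of odd square, since $X-F$
does. By Freedman's theorem $M$ is homeomorphic to $m\cpk\#n\cpkk$, and
Lemma~\ref{l:knot} gives the two infinite families. Finally
$c_1^2(M)=8\chi_h+s$, where $s$ can be any integer with
$1\leq s\leq\frac13\chi_h$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBKP} A. Akhmedov, S. Baldridge, R. \.I. Baykur, P. Kirk and B. D. Park,
\emph{Simply connected minimal symplectic 4--manifolds with signature less than
$-1$}, J. Eur. Math. Soc. \textbf{12} (2010), 133--161.

\bibitem{AP} A. Akhmedov and B. D. Park, \emph{Exotic smooth structures on small
4--manifolds with odd signatures}, Invent. Math. \textbf{181} (2010), 577--603.

\bibitem{AP2} A. Akhmedov and B. D. Park, \emph{Homotopy four--spheres, projective
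planes, and circle surgery}, arXiv:2612.08655.

\bibitem{AS} A. Akhmedov and S. Sakall{\i}, \emph{On the geography of simply
connected nonspin symplectic 4--manifolds with nonnegative signature},
arXiv:1506.00230.

\bibitem{ASY} A. Akhmedov, S. Sakall{\i} and S.-K. Yeung, \emph{Complex ball
quotients and new symplectic 4--manifolds with nonnegative signatures},
arXiv:2102.05265.

\bibitem{ADK} D. Auroux, S. K. Donaldson and L. Katzarkov, \emph{Luttinger surgery
along Lagrangian tori and non--isotopy for singular symplectic plane curves},
Math. Ann. \textbf{326} (2003), 185--203.

\bibitem{Bay} R. \.I. Baykur, \emph{Small exotic 4--manifolds with signature zero},
arXiv:2611.39081.

\bibitem{BH} R. \.I. Baykur and N. Hamada, \emph{Exotic 4--manifolds with signature
zero}, Selecta Math.

\bibitem{Be} A. Beauville, \emph{Les familles stables de courbes elliptiques sur
$\mathbf P^1$ admettant quatre fibres singuli\`eres}, C. R. Acad. Sci. Paris
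\textbf{294} (1982), 657--660.

\bibitem{DS} L. F. Di Cerbo and M. Stover, \emph{Bielliptic ball quotient
compactifications and lattices in $PU(2,1)$ with finitely generated commutator
subgroup}, Ann. Inst. Fourier \textbf{67} (2017), 315--328.

\bibitem{FPS} R. Fintushel, B. D. Park and R. Stern, \emph{Reverse engineering small
4--manifolds}, Algebr. Geom. Topol. \textbf{7} (2007), 2103--2116.

\bibitem{FS} R. Fintushel and R. Stern, \emph{Knots, links, and 4--manifolds},
Invent. Math. \textbf{134} (1998), 363--400.

\bibitem{FS6} R. Fintushel and R. Stern, \emph{Six lectures on four 4--manifolds},
in: Low dimensional topology, IAS/Park City Math. Ser. \textbf{15}, Amer. Math.
Soc., 2009, 265--315.

\bibitem{Fr} M. Freedman, \emph{The topology of four--dimensional manifolds},
J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{GS} D. Gay and A. Stipsicz, \emph{Symplectic surgeries and normal surface
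singularities}, Algebr. Geom. Topol. \textbf{9} (2009), 2203--2223.

\bibitem{Go} R. Gompf, \emph{A new construction of symplectic manifolds},
Ann. of Math. \textbf{142} (1995), 527--595.

\bibitem{HK} M. Hamilton and D. Kotschick, \emph{Minimality and irreducibility of
symplectic four--manifolds}, Int. Math. Res. Not. (2006), Art. ID 35032.

\bibitem{Hi} F. Hirzebruch, \emph{Chern numbers of algebraic surfaces: an example},
Math. Ann. \textbf{266} (1984), 351--356.

\bibitem{Mo} B. Moishezon, \emph{Complex surfaces and connected sums of complex
projective planes}, Lecture Notes in Math. \textbf{603}, Springer, 1977.

\bibitem{St} A. Stipsicz, \emph{Simply connected symplectic 4--manifolds with
positive signature}, Turkish J. Math. \textbf{23} (1999), 145--150.

\bibitem{SS} A. Stipsicz and Z. Szab\'o, \emph{Small exotic 4--manifolds with
$b_2^+=3$}, Bull. London Math. Soc. \textbf{38} (2006), 501--506.

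\bibitem{Sy1} M. Symington, \emph{A new symplectic surgery: the 3--fold sum},
Topology Appl. \textbf{88} (1998), 27--53.

\bibitem{Sy2} M. Symington, \emph{Generalized symplectic rational blowdowns},
Algebr. Geom. Topol. \textbf{1} (2001), 503--518.

\bibitem{T1} C. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms},
Math. Res. Lett. \textbf{1} (1994), 809--822.

\bibitem{T2} C. Taubes, \emph{More constraints on symplectic forms from
Seiberg--Witten invariants}, Math. Res. Lett. \textbf{2} (1995), 9--13.

\end{thebibliography}

\end{document}
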